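\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{rmkx}[thm]{Remark}
\newenvironment{rmk}
{\pushQED{\qed}\renewcommand{\qedsymbol}{$\triangle$}\rmkx}
{\popQED\endrmkx}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\arcsinh}{\operatorname{arcsinh}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\title{Curves over $\Q$ with logarithmic systole in every genus}
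\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  For every $g\ge 2$ we construct a curve of genus $g$, defined over the rational numbers, whose hyperbolic metric has systole at least $\log g-O(1)$. The curves are obtained from modular curves of level $3^n$ by extracting roots of two modular units. The first root brings the genus close to $g$, and the second corrects it exactly.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A \emph{curve over $\Q$} will mean a smooth, projective, geometrically connected algebraic curve $X$ defined over the rational numbers. If its genus is at least $2$, the Riemann surface $X(\C)$ carries a unique conformal metric of curvature $-1$. We write $\sys(X)$ for the \emph{systole} of this metric, the least length of a closed geodesic. It has recently been shown that there are hyperbolic surfaces of every genus $g$ with systole of order $\log g$. These constructions are geometric, and give no control over the field of definition. Here we ask whether such surfaces can be cut out by equations with rational coefficients. We show that they can, with a systole as large as any so far published for all genera.

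\begin{thm}\label{thm:main}
  There is a constant $C$ such that for every $g\ge 2$ there exists a curve $X_g$ over $\Q$ of genus $g$ with
  \begin{align*}
    \sys(X_g)\ge \log g-C.
  \end{align*}
  For all sufficiently large $g$ one can take $C=10$.
\end{thm}

In particular, the locus in the moduli space $\mathcal M_g$ where the systole is at least $\log g-C$ always contains a rational point. We have not seen the question posed in print, but as far as we know it was open even whether some fixed number field has curves of every genus with systole tending to infinity. If one forgets about the field, the theorem slightly improves the bound $\log g-12\log\log g$ of Cai \cite{cai26}.

The order of growth cannot be improved. A closed hyperbolic surface $X$ of genus $g$ has area $4\pi(g-1)$ and contains an embedded open disc of radius $\sys(X)/2$, so
\begin{align*}
  \sys(X)\le 2\log(4g-2).
\end{align*}
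We do not determine the best coefficient of $\log g$; see Remark \ref{rmk:constant}.

\begin{rmk}
  Points with algebraic coordinates are dense in $\mathcal M_g(\C)$, so any surface with large systole can be perturbed to one defined over some number field. No such argument should be available over $\Q$. For $g\ge 24$ the variety $\mathcal M_g$ is of general type \cite{hm82,eh87}, and the Bombieri--Lang conjecture then predicts that its points over any fixed number field lie in a proper subvariety.
\end{rmk}

\paragraph{Previous work.}

Brooks \cite{brooks88} showed that congruence covers of a compact arithmetic surface have logarithmic systole, and Buser--Sarnak \cite{bs94} obtained the bound $\frac43\log g-O(1)$ for such covers. Brooks \cite{brooks99} later compared the geometry of a surface with large cusps to that of its compactification. This applies to the modular curves $X(N)$, which have models over $\Q$. All of these examples occur in a sparse set of genera.

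Katz--Sabourau \cite{ks25} reached every genus, with coefficient $19/120$ in front of $\log g$, by attaching handles to arithmetic surfaces. The coefficient was raised to $2/9$ by Liu--Petri \cite{lp}, using a random construction, and to $1$ by Cai \cite{cai26}. We share with \cite{ks25} the plan of filling the gaps in an arithmetic sequence, but attaching a handle does not respect the field of definition, so we need a different operation.

Other geometric properties have been realized in every genus over a fixed field. Arbarello--Bruno--Farkas--Sacc\`a \cite{abfs16} found Brill--Noether--Petri general curves over $\Q$ of every genus. Elkies et al.\ \cite{ehkpwz04} used branched double covers to pass from a sequence of curves with many points over a finite field to curves of every genus.

\paragraph{Summary of proof.}

Any cover of $X(N)$ branched only over the cusps has systole at least $4\log N-O(1)$ (Proposition \ref{prop:covers}). So it is enough to find such a cover, defined over $\Q$ and of genus exactly $g$, with $N$ of order $g^{1/4}$. We take $N$ to be a power of $3$. For these levels the group of divisor classes of degree zero supported on the cusps has odd order (Lemma \ref{lem:odd}). It follows that every non-empty Galois-stable set of cusps of even size is the branch locus of a double cover over $\Q$. We combine such a double cover with a cyclic cover whose degree $d$ is of order $N$. Changing $d$ moves the genus in steps of order $N^3$, and changing the branch locus of the double cover fills in all the values between the steps.

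\section{Covers branched over the cusps}
\label{sec:covers}

We begin with the geometric part of the argument, in which fields of definition play no role. Let $\Gamma(N)$ be the kernel of $\SL_2(\Z)\to\SL_2(\Z/N)$, let $Y(N)=\Gamma(N)\backslash\HH$, and let $X(N)$ be the compact Riemann surface obtained by adding the cusps. It has genus at least $2$ when $N\ge 7$.

\begin{prop}\label{prop:covers}
  Let $N$ be sufficiently large. If $X$ is a compact connected Riemann surface with a non-constant holomorphic map to $X(N)$ that is unramified over $Y(N)$, then
  \begin{align*}
    \sys(X)\ge 4\log N-5.
  \end{align*}
\end{prop}

The corresponding bound for the punctured surface is a short computation with traces. Filling in the punctures shrinks the hyperbolic metric, and we have to show that this costs only an additive constant. The following is a quantitative form of the comparison in \cite{brooks99}. As there, the main tool is Ahlfors' extension of the Schwarz lemma \cite{ahlfors38}. For a surface with cusps, $\sys$ still denotes the least length of a closed geodesic.

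\begin{lemma}\label{lem:fill}
  Let $X$ be a compact Riemann surface of genus at least $2$, and let $Y\subset X$ be the complement of a finite set, with its complete hyperbolic metric. Suppose that the cusps of $Y$ have disjoint embedded closed horoball neighborhoods, each with boundary of length at least $L>2\pi$. Then
  \begin{align*}
    \sys(X)\ge \left(1-\frac{4\pi^2}{L^2}\right)^{1/2}\left(1+\frac{1}{\log(L/\pi)}\right)^{-1}\sys(Y).
  \end{align*}
\end{lemma}

\begin{proof}
  We first define a conformal metric $\rho$ on $X$. Outside the horoball neighborhoods it is the hyperbolic metric of $Y$. A neighborhood with boundary length $w\ge L$ is the quotient of $\{\tau=x+iy: y\ge 1\}$ by $\tau\mapsto\tau+w$, with metric $|d\tau|/y$. Put $a=2\pi/w<1$, and define $\alpha>0$ by $\tanh\alpha=a$. The coordinate $z=\exp(ia(\tau-i)-\alpha)$ identifies the neighborhood, with its puncture filled in, with the disc $|z|\le e^{-\alpha}$. On this disc we set
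  \begin{align*}
    \rho:=\cosh\alpha\cdot\frac{2|dz|}{1-|z|^2}=\frac{a\cosh\alpha}{\sinh(a(y-1)+\alpha)}\,|d\tau|.
  \end{align*}
  At $y=1$ the coefficient of $|d\tau|$ has value $1$ and derivative $-1$, as does $1/y$. So $\rho$ is $C^1$ and piecewise smooth. Its curvature on the disc is $-1/\cosh^2\alpha=-(1-a^2)$.

  Let $\sigma$ be the hyperbolic metric of $X$, and let $\lambda=(1-4\pi^2/L^2)^{1/2}$. In a local coordinate, identify each metric with its density. Since $\rho$ is $C^1$, the distributional Laplacian of $\log\rho$ has no singular part along the horocycles, and so $\Delta\log\rho\ge\lambda^2\rho^2$. Also $\Delta\log\sigma=\sigma^2$. Hence the continuous function $\log(\lambda\rho/\sigma)$ on $X$ is strictly subharmonic wherever it is positive. It cannot have a positive maximum, so
  \begin{align}
    \label{eq:ahlfors}
    \sigma\ge\lambda\rho.
  \end{align}

  Next consider an arc in one of the discs, with endpoints on the boundary at distance $t\in[0,w/2]$ along the horocycle. Put $b=\sin(at/2)/a\le 1/a$. The distance $\delta$ between the endpoints in the metric $2|dz|/(1-|z|^2)$ satisfies
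  \begin{align*}
    \sinh(\delta/2)=\frac{\sin(at/2)}{\sinh\alpha}=\frac{b}{\cosh\alpha}.
  \end{align*}
  By concavity of $\arcsinh$, the $\rho$-length of the arc is therefore at least
  \begin{align}
    \label{eq:old-arc}
    2\cosh\alpha\cdot\arcsinh(b/\cosh\alpha)\ge 2\arcsinh b.
  \end{align}
  The same endpoints are joined, inside the horoball neighborhood, by a geodesic arc of $Y$ of length $2\arcsinh(t/2)$. Since $\arcsin s\le s+s^3$ on $[0,1]$, we have $t/2=\arcsin(ab)/a\le b(1+a^2b^2)$. For $\kappa\ge1$ we have $\arcsinh(\kappa b)\le\arcsinh b+\log\kappa$, so
  \begin{align*}
    \arcsinh(t/2)\le\arcsinh b+a^2b^2.
  \end{align*}
  The function $b^2/\arcsinh b$ is increasing, so $a^2b^2\le\arcsinh b/\arcsinh(1/a)$. Moreover $\arcsinh(1/a)\ge\log(2/a)\ge\log(L/\pi)$. Thus
  \begin{align}
    \label{eq:new-arc}
    2\arcsinh(t/2)\le\left(1+\frac1{\log(L/\pi)}\right)\cdot 2\arcsinh b.
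  \end{align}

  Finally let $\gamma$ be a shortest closed geodesic of $X$. It is not contained in any of the discs. Since $\gamma$ and the boundaries of the discs are real analytic, it passes through the discs in finitely many arcs. Replace each of these by the geodesic arc of $Y$ just described. The result is a loop $\gamma'$ in $Y$ that is homotopic to $\gamma$ in $X$. So in $Y$ it is neither contractible nor homotopic into a cusp, and its length in $Y$ is at least $\sys(Y)$. By \eqref{eq:old-arc} and \eqref{eq:new-arc},
  \begin{align*}
    \sys(Y)\le\left(1+\frac1{\log(L/\pi)}\right)\length_\rho(\gamma),
  \end{align*}
  and by \eqref{eq:ahlfors}, $\length_\rho(\gamma)\le\sys(X)/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:covers}]
  Let $Y\subset X$ be the preimage of $Y(N)$. Then $Y=\Gamma\backslash\HH$ for a subgroup $\Gamma\subset\Gamma(N)$ of finite index. An element $I+NA$ of $\Gamma(N)$ has determinant $1$, so its trace is $2-N^2\det A$. If it is hyperbolic, its trace has absolute value at least $N^2-2$, and it has an eigenvalue of absolute value at least $N^2-3$. Hence
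  \begin{align*}
    \sys(Y)\ge 2\log(N^2-3).
  \end{align*}
  Distinct $\SL_2(\Z)$-translates of the horoball $\{\operatorname{Im}\tau\ge2\}$ are disjoint, and every cusp of $\Gamma$ has width at least $N$. So Lemma \ref{lem:fill} applies with $L=N/2$. The lower bound that it gives depends only on $N$, and equals $4\log N-4+o(1)$ as $N\to\infty$.
\end{proof}

\section{Every genus}
\label{sec:every}

It remains to find enough covers over $\Q$ to which Proposition \ref{prop:covers} applies. We will adjoin roots of \emph{modular units}, which are the functions on $X(N)$ whose zeros and poles all lie at cusps. From now on $N=3^n$ with $n\ge1$.

We first recall the rational structure on $X(N)$; see \cite[Theorem 6.6 and Proposition 6.9]{shimura71}. Let $q=e^{2\pi i\tau}$ and $\zeta_N=e^{2\pi i/N}$. The meromorphic functions on $X(N)$ whose expansion in $q^{1/N}$ has rational coefficients form a field $K_N$. This is the function field of a curve over $\Q$ with complex points $X(N)$. The group $\GL_2(\Z/N)$ acts on the right on $K_N(\zeta_N)$. An element of $\SL_2(\Z)$ acts by composition, and $D_t=\operatorname{diag}(1,t)$ acts by applying $\zeta_N\mapsto\zeta_N^t$ to the coefficients of the expansion.

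The cusps of $X(N)$ correspond to the vectors $x=(x_1,x_2)\in(\Z/N)^2$ of order $N$, up to sign. The cusp $\gamma\infty$ corresponds to the first column of $\gamma\in\SL_2(\Z)$, and the order $\ord_x(f)$ of a function there is the order of $f\circ\gamma$ in $q^{1/N}$. In particular, the cusps are defined over $\Q(\zeta_N)$. The action of $D_t$ does not change the order of an expansion, and the first column of $D_t\gamma D_t^{-1}$ is $(x_1,tx_2)$. So $\ord_x(f^{D_t})=\ord_{(x_1,tx_2)}(f)$, and the Galois orbit of the cusp $x$ is
\begin{align}
  \label{eq:orbit}
  \{\pm(x_1,tx_2): t\in(\Z/N)^\times\}.
\end{align}
For instance, the cusp $\infty=\pm(1,0)$ is rational. Recall also that a Galois-invariant divisor that is principal over $\C$ is the divisor of an element of $K_N$, because the dimension of a Riemann--Roch space does not change under extension of the ground field.

Our units come from the derivative of the Weierstrass function. For non-zero $v=(v_1,v_2)\in(\Z/N)^2$, set
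\begin{align*}
  P_v(\tau):=\wp'\left(\frac{v_1\tau+v_2}{N};\ \Z\tau+\Z\right).
\end{align*}
This has no zeros or poles in $\HH$, since $\wp'$ vanishes only at the points of order $2$. Under the weight $3$ action of $\gamma\in\SL_2(\Z)$ it is sent to $P_{v\gamma}$. Hence each ratio $P_v/P_{v'}$ is a modular unit. By \cite[Theorem I.6.2]{silverman94},
\begin{align*}
  P_v=(2\pi i)^3\sum_{m\in\Z}F\left(\zeta_N^{v_2}q^{(mN+v_1)/N}\right),\qquad F(T)=\frac{T(1+T)}{(1-T)^3}.
\end{align*}
As $F(1/T)=-F(T)$, the term indexed by $m$ has order $|mN+v_1|$ in $q^{1/N}$. (If $mN+v_1=0$, then $\zeta_N^{v_2}\ne\pm1$ and the term is a non-zero constant.) Since $N$ is odd, exactly one term has least order. Writing $\|j\|$ for the distance from $j$ to $N\Z$, we conclude that
\begin{align}
  \label{eq:order}
  \ord_x(P_v/P_{v'})=\|v\cdot x\|-\|v'\cdot x\|.
\end{align}

For double covers only the parities of these orders matter. The next lemma shows that they are as independent as possible. It is here that we use the choice $N=3^n$, through the fact that $2$ is a primitive root modulo every power of $3$. The argument with Galois conjugates is modeled on Washington's proof that generalized Bernoulli numbers rarely vanish modulo a fixed prime \cite{washington78}.

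\begin{lemma}\label{lem:parity}
  The functions $x\mapsto\|v\cdot x\|\bmod 2$, for non-zero $v\in(\Z/N)^2$, span the space of all $\F_2$-valued functions on the set of cusps of $X(N)$.
\end{lemma}

\begin{proof}
  We may extend scalars to an algebraic closure $k$ of $\F_2$. Let $\mu_N\subset k^\times$ be the group of $N$th roots of unity, with generator $\zeta$. Let $G_n=(\Z/N)^\times/\{\pm1\}$, a cyclic group of order $3^{n-1}$. For $\eta\in\mu_N\setminus\{1\}$ put $c(\eta)=1/(\eta+\eta^{-1})$.

  We first show, by induction on $n$, that
  \begin{align}
    \label{eq:nonzero}
    S(\chi):=\sum_{t\in G_n}\chi(t)\,c(\zeta^t)\ne0\quad\text{for every character }\chi:G_n\to k^\times.
  \end{align}
  For $n=1$ the sum has a single term. Let $n\ge2$. If $\xi\in\mu_{N/3}\setminus\{1\}$, then as $\eta$ runs over the cube roots of $\xi$, the elements $\eta+\eta^{-1}$ are the three roots of $T^3+T+(\xi+\xi^{-1})$. Summing their reciprocals gives $\sum_{\eta^3=\xi}c(\eta)=c(\xi)$. A character that is not injective factors through $G_{n-1}$, and this identity shows that $S(\chi)$ equals the corresponding sum for $N/3$ and $\zeta^3$. So it is non-zero by induction.

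  Now suppose that $\chi$ is injective and $S(\chi)=0$. Squaring is additive in $k$, and $c(\eta)^2=c(\eta^2)$, so
  \begin{align*}
    S(\chi)^2=\chi(2)^{-2}S(\chi^2).
  \end{align*}
  Thus $S$ vanishes at $\chi^{2^i}$ for all $i$. Since $2$ generates $(\Z/3^{n-1})^\times$, these are all the injective characters. By Fourier inversion on the odd order group $G_n$, the function $t\mapsto c(\zeta^t)$ is then invariant under the subgroup of order $3$. But this function is injective, because $\eta+\eta^{-1}$ determines $\eta$ up to inversion. This contradiction proves \eqref{eq:nonzero}.

  Next, define functions $\Z/N\to k$ by $\varphi(j)=\|j\|\bmod 2$ and $e_\eta(j)=\eta^j+\eta^{-j}$. Let $W$ be the span of the dilates $j\mapsto\varphi(aj)$, for $a\in\Z/N$. We show, again by induction, that $W$ contains $e_\eta$ for every $\eta\in\mu_N$. The function $j\mapsto\varphi(3j)$ is the analogue of $\varphi$ for $N/3$, so we may assume this for $\eta\in\mu_{N/3}$. (For $n=1$ this just says that $e_1=0$ lies in $W$.) We have
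  \begin{align}
    \label{eq:fourier}
    \varphi(j)=\sum_{\eta\in\mu_N\setminus\{1\}}c(\eta)\,\eta^{2j}.
  \end{align}
  Indeed, both sides vanish at $j=0$, the right side because $c(\eta)=c(\eta^{-1})$. The sum of the values of the right side at $j$ and $j+1$ is $\sum_{\eta\ne1}\eta^{2j+1}$. This is $0$ if $N$ divides $2j+1$, and $1$ otherwise, and the same holds for $\varphi(j)+\varphi(j+1)$.

  Replace $j$ by $aj/2$ in \eqref{eq:fourier}, where $a$ is a unit, and discard the terms with $\eta\in\mu_{N/3}$, whose sum is already in $W$. We get $\sum_{t\in G_n}c(\zeta^t)e_{\zeta^{at}}\in W$. Multiplying by $\chi(a)^{-1}$ and summing over $a\in G_n$ gives
  \begin{align*}
    S(\chi)\sum_{a\in G_n}\chi(a)^{-1}e_{\zeta^a}\in W.
  \end{align*}
  By \eqref{eq:nonzero} and Fourier inversion, each $e_{\zeta^a}$ lies in $W$. This completes the induction.

  It follows that the span of the functions in the statement contains $x\mapsto\zeta^{v\cdot x}+\zeta^{-v\cdot x}$ for every $v$. Any function on the cusps extends by zero to an even function $\psi$ on $(\Z/N)^2$ with $\psi(0)=0$. Write $\psi(x)=\sum_v\hat\psi(v)\zeta^{v\cdot x}$. Then $\hat\psi(v)=\hat\psi(-v)$, and so, in characteristic $2$, $\hat\psi(0)=\psi(0)=0$. Hence $\psi$ is a combination of the functions $\zeta^{v\cdot x}+\zeta^{-v\cdot x}$.
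\end{proof}

By the Manin--Drinfeld theorem, every divisor of degree zero supported on the cusps has a principal multiple. The resulting finite groups of divisor classes were studied by Kubert--Lang \cite{kl81}. We need to know that for our levels the multiple can be taken to be odd.

\begin{lemma}\label{lem:odd}
  The divisors of modular units form a subgroup of odd index in the group $\mathcal D$ of divisors of degree zero supported on the cusps of $X(N)$. Consequently, if $B$ is a Galois-stable set of cusps of even cardinality, there is a modular unit $u\in K_N$ that has odd order exactly at the points of $B$.
\end{lemma}

\begin{proof}
  The quotient $\mathcal D/2\mathcal D$ is the hyperplane of $\F_2$-valued functions on the cusps with sum zero. The differences of the members of a spanning set span a subspace of codimension at most one. So by \eqref{eq:order} and Lemma \ref{lem:parity}, the divisors of the units $P_v/P_{v'}$ span $\mathcal D/2\mathcal D$. The quotient of $\mathcal D$ by the divisors of modular units is therefore a finitely generated abelian group on which multiplication by $2$ is surjective. Such a group is finite, of some odd order $h$.

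  Given $B$, the divisor $h\left(\sum_{x\in B}[x]-|B|\,[\infty]\right)$ is principal and Galois-invariant, so it is the divisor of some $u\in K_N$. Its odd coefficients are exactly those at the points of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Suppose that $N=3^n\ge27$, and put $M=N^2/27$. The curve $X(N)$ has $12M$ cusps, each of width $N$. So its degree over $X(1)$ is $12MN$, and $Y(N)$ has Euler characteristic $-2MN$.

  Let $v=(N/9,0)$, and consider the modular unit $P_vP_{2v}/P_{3v}^2$. By \eqref{eq:order}, its order at a cusp $x$ depends only on $\pm x_1$ modulo $9$, as follows.
  \begin{center}
    \renewcommand{\arraystretch}{1.2}
    \begin{tabular}{c|ccccc}
      $x_1 \bmod 9$ & $0$ & $\pm1$ & $\pm2$ & $\pm3$ & $\pm4$\\
      \hline
      number of cusps & $M$ & $3M$ & $3M$ & $2M$ & $3M$\\
      order & $0$ & $-N/3$ & $0$ & $2N/3$ & $-N/9$
    \end{tabular}
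  \end{center}
  This divisor is Galois-invariant by \eqref{eq:orbit}, so it is the divisor of some $f\in K_N$. Let $d$ be a positive integer prime to $6$. All the non-zero orders in the table are prime to $d$. So adjoining $f^{1/d}$ gives a cover of degree $d$ that is totally ramified over $8M$ cusps, and unramified over the other $4M$.

  We will branch the double cover over cusps of both kinds. For $i=1,2$, let
  \begin{align*}
    A_i:=\{\pm(x_1,x_2): x_1\equiv i \bmod 9,\ x_2\equiv0\bmod 3\}.
  \end{align*}
  These are disjoint sets of $M$ cusps each. The cover of degree $d$ is totally ramified over $A_1$, and unramified over $A_2$.

  \begin{claim}\label{claim:subsets}
    For $i=1,2$ and every integer $b$ with $0\le b\le M$, the set $A_i$ has a Galois-stable subset of cardinality $b$.
  \end{claim}

  \begin{proof}
    By \eqref{eq:orbit}, a Galois orbit in $A_i$ is determined by one of the $N/9$ values of $x_1$, together with the additive order $3^j$ of $x_2$, where $0\le j\le n-1$. It has size $1$ if $j=0$, and size $2\cdot3^{j-1}$ otherwise. In the second case, the orbits with smaller $j$ have total size $(N/9)\cdot3^{j-1}\ge3^j$. So if we list the orbits by increasing size, each has size at most one more than the total size of those before it. By induction along the list, unions of orbits have every cardinality from $0$ to $M$.
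  \end{proof}

  Let $b_1,b_2\in[0,M]$ be integers whose sum is even and positive. Choose Galois-stable sets $B_i\subset A_i$ of cardinality $b_i$, and let $u\in K_N$ be the unit given by Lemma \ref{lem:odd} for $B_1\cup B_2$. Consider the field
  \begin{align*}
    K_N\left(f^{1/d},u^{1/2}\right).
  \end{align*}
  Over $\C$, the two roots generate cyclic extensions of coprime degrees $d$ and $2$, since each is totally ramified at some cusp. So the degree of this field over $K_N$ is $2d$, and remains $2d$ after extending scalars to $\C$. It is therefore the function field of a geometrically connected curve $X$ over $\Q$. The map $X\to X(N)$ is unramified over $Y(N)$, because $f$ and $u$ are modular units.

  Since the degrees are coprime, the number of points of $X$ above a cusp is the product of the corresponding numbers for the two covers. So the total number of points above the cusps is $2(8M+4Md)-b_1-db_2$. The complement of these points has Euler characteristic $-4dMN$, and hence
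  \begin{align}
    \label{eq:genus}
    2\genus(X)-2=E(d)+b_1+db_2,\qquad E(d):=4M\bigl(d(N-2)-4\bigr).
  \end{align}

  Now let $g$ be large. We choose the parameters in three steps.
  \begin{enumerate}[(i)]
  \item Let $N$ be the power of $3$ with $2N^4\le g<162N^4$.

  \item Let $d$ be the largest integer prime to $6$ with $E(d)<2g-2$. The integer $16N+1$ is prime to $6$, and $E(16N+1)<64N^4/27<2g-2$, so $d>16N$. Also $E(d)<324N^4$, so $d=O(N)$. In particular $d\le M$ once $g$ is large.

  \item Put $r=2g-2-E(d)$, a positive even integer. The next integer prime to $6$ after $d$ is at most $d+4$, so
    \begin{align*}
      r\le E(d+4)-E(d)=16M(N-2)<dM.
    \end{align*}
    Write $r=b_1+db_2$ with $0\le b_1<d$. Then $b_1,b_2\in[0,M]$. Their sum is positive, and it is even because $r$ is even and $d$ is odd.
  \end{enumerate}

  By \eqref{eq:genus}, the resulting curve $X_g$ has genus $g$. By Proposition \ref{prop:covers} and (i),
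  \begin{align*}
    \sys(X_g)\ge4\log N-5>\log g-\log162-5.
  \end{align*}
  The proof of the proposition gives $4+o(1)$ in place of $5$. Since $\log162+4<10$, we get $\sys(X_g)\ge\log g-10$ for all sufficiently large $g$. For each of the finitely many remaining genera we take any curve over $\Q$, such as the smooth model of $y^2=x^{2g+1}+1$, and increase $C$ accordingly.
\end{proof}

\begin{rmk}\label{rmk:constant}
  The curve $X(N)$ itself has genus of order $N^3$, so Proposition \ref{prop:covers} gives it systole at least $\frac43\log g-O(1)$. We obtain only the coefficient $1$ because our covers have degree of order $N$. Branching a cover of degree $d$ over the cusps changes its genus by at most $O(dN^2)$, and this has to span a gap of order $N^3$.

  We do not know whether curves over $\Q$ attain the coefficient $4/3$ in every large genus.
\end{rmk}

\begin{thebibliography}{EHK{\etalchar{+}}04}
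\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[ABFS16]{abfs16}
E.~Arbarello, A.~Bruno, G.~Farkas, and G.~Sacc\`a, \emph{Explicit Brill--Noether--Petri general curves}, Comment. Math. Helv. \textbf{91} (2016), 477--491.

\bibitem[Ahl38]{ahlfors38}
L.~V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem[Bro88]{brooks88}
R.~Brooks, \emph{Injectivity radius and low eigenvalues of hyperbolic manifolds}, J. Reine Angew. Math. \textbf{390} (1988), 117--129.

\bibitem[Bro99]{brooks99}
R.~Brooks, \emph{Platonic surfaces}, Comment. Math. Helv. \textbf{74} (1999), 156--170.

\bibitem[BS94]{bs94}
P.~Buser and P.~Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

\bibitem[Cai26]{cai26}
Y.~Cai, \emph{A note on surfaces with large systoles}, arXiv:2608.26660 (2026).

\bibitem[EH87]{eh87}
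D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\ge 23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem[EHK+04]{ehkpwz04}
N.~D. Elkies, E.~W. Howe, A.~Kresch, B.~Poonen, J.~L. Wetherell, and M.~E. Zieve, \emph{Curves of every genus with many points, II: Asymptotically good families}, Duke Math. J. \textbf{122} (2004), 399--422.

\bibitem[HM82]{hm82}
J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--88.

\bibitem[KL81]{kl81}
D.~S. Kubert and S.~Lang, \emph{Modular units}, Grundlehren Math. Wiss., vol.~244, Springer, 1981.

\bibitem[KS25]{ks25}
M.~G. Katz and S.~Sabourau, \emph{Logarithmic systolic growth for hyperbolic surfaces in every genus}, Proc. Amer. Math. Soc. \textbf{153} (2025), 325--330.

\bibitem[LP23]{lp}
M.~Liu and B.~Petri, \emph{Random surfaces with large systoles}, arXiv:2312.11428 (2023).

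\bibitem[Shi71]{shimura71}
G.~Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

\bibitem[Sil94]{silverman94}
J.~H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Grad. Texts in Math., vol.~151, Springer, 1994.

\bibitem[Was78]{washington78}
L.~C. Washington, \emph{The non-$p$-part of the class number in a cyclotomic $\mathbb{Z}_p$-extension}, Invent. Math. \textbf{49} (1978), 87--97.

\end{thebibliography}

\end{document}
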